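# The computational threshold for solving corrupted Gaussian linear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** An adversary alters a fraction $\beta$ of the right-hand side of a Gaussian system with $m$ equations and $n$ unknowns. With $m=O(n)$ the solution is identifiable for all $\beta<1/2$, but linear programming recovers it only for $\beta<0.239$. We give a nearly linear-time decoder that works up to a constant $\beta_2\in(0.311,0.318)$. We prove a matching lower bound for low-degree polynomials: beyond $\beta_2$ they need $n^{3/2-o(1)}$ equations. More generally, we determine the exponent of $m$ at every corruption level outside a discrete set of thresholds. We also address two questions of Steinerberger on the quantile Kaczmarz method. It has a barrier at or below $23.91\%$ adversarial corruption, and its threshold for random Gaussian corruption is exactly $1/(1+\sqrt{2/27})\approx78.6\%$.

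## 1. Introduction

Let $A\in\mathbb R^{m\times n}$, $n\ge2$, have independent $N(0,I_n)$ rows $a_i$. An adversary who knows $A$ and $x^*$ changes up to $\beta m$ entries of $Ax^*$ and hands us the result $b$. How large can $\beta$ be if we are to recover $x^*$ efficiently? (Rows uniform on a sphere reduce to this model by randomly rescaling the equations.)

Steinerberger [1] asked this for the quantile randomized Kaczmarz method (QRK) of Haddock, Needell, Rebrova and Swartworth [2]. His Question 1 asks whether QRK absorbs $(50-\varepsilon)\%$ adversarial corruption or meets an earlier barrier. His Question 2 asks how much random Gaussian corruption it absorbs, and suggests $(100-\varepsilon)\%$ as a possibility.

### Previous results

* **QRK.** The bound in [1] is $0.56\%$, conditional on a heuristic that has since been proved [3, §7]. For streaming QRK, Battaglia et al. [4] reach about $7\%$ with random corruption locations and $32\%$ with oblivious corruption.
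* **Efficient decoding with $m=O(n)$.** Following Candès and Tao [5], Dwork, McSherry and Talwar [6] showed that $\ell_1$ minimization has the sharp threshold $0.239\ldots$; see also [7]. Nonconvex $\ell_p$ minimization approaches $1/2$ [7, 8] but is not known to be tractable. To my knowledge, no polynomial-time decoder was known to pass $0.239$ with $m=O(n)$.
* **Larger $m$.** Sum-of-squares algorithms list-decode at any $\beta<1$ from $n^{\mathrm{poly}(1/(1-\beta))}$ equations, even if rows are corrupted too [9]. That harder model has statistical query lower bounds of the same form, with a different exponent [10]. Computational barriers for the estimation rate under response contamination appear in [11].

### Results

Let $\gamma$ be the standard Gaussian law, $\phi$ its density, and $h_j$ its orthonormal Hermite polynomials. Call a pair $(Y,Z)$ of real random variables **$k$-blind** if $Z\sim\gamma$ and $\mathbb E[h_j(Z)\mid Y]=0$ for $1\le j\le k$. Thus observing $Y$ does not change the first $k$ moments of $Z$. Define the nondecreasing sequence
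$$\beta_k=\inf\{\mathbb P(Y\ne Z):\ (Y,Z)\text{ is $k$-blind}\}.$$

Call $x^*$ a **$(\beta,\sigma)$-solution** if $|b_i-\langle a_i,x^*\rangle|\le\sigma$ for at least $(1-\beta)m$ indices. If the uncorrupted equations are exact, $\sigma>0$ may be chosen freely. Running times count real arithmetic operations.

**Theorem 1 (decoding).** Fix $k\ge2$, $\beta<\beta_k$ and $\eta>0$. There are a constant $C$ and a deterministic algorithm with the following property. Suppose
$$m\ge Cn\quad(k=2),\qquad m\ge Cn^{k/2}\log n\quad(k\ge3).$$
With probability at least $1-\eta$ over $A$, simultaneously for all inputs $b\in\mathbb R^m$ and $0<\sigma\le R$, the algorithm returns at most $4/(1-\beta)$ vectors, and every $(\beta,\sigma)$-solution of norm at most $R$ is within $C\sigma$ of one of them. If $\beta<1/2$, it returns a single vector.

The running time is $\mathrm{poly}(m)\,\ell$, where $\ell=2+\log(R/\sigma)$. For $k=2$, a randomized version runs in time $O(mn\,\ell\log(n\ell))$ and succeeds on each input with probability at least $1-\eta$.

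For the converse, let $\beta>\beta_k$ and fix a $k$-blind pair with $\mathbb P(Y\neq Z)<\beta$. Consider two laws for $(A,b)$.

* Under $\mathsf P$, the vector $x^*$ is uniform on the unit sphere, and the $b_i$ are drawn independently from the law of $Y$ given $Z=\langle a_i,x^*\rangle$. With high probability at most $\beta m$ equations are corrupted.
* Under $\mathsf Q$, the $b_i$ are independent copies of $Y$, independent of $A$.

**Theorem 2 (low-degree lower bound).** Suppose $\theta:=2m^{1/(k+1)}\sqrt{D/n}\le1/2$. Let $f(A,b)\in L^2(\mathsf Q)$ be a polynomial of degree at most $D$ in $A$, with arbitrary dependence on $b$. Then
$$(\mathbb E_{\mathsf P}f-\mathbb E_{\mathsf Q}f)^2\le2\theta^{k+1}\operatorname{Var}_{\mathsf Q}f .$$

So if $m\le n^{(1-\varepsilon)(k+1)/2}$, polynomials of degree $o(n^\varepsilon)$ cannot separate the corrupted system from pure noise. Any successful decoder does distinguish the two (§4).

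**Theorem 3 (the thresholds).**

* (a) $\beta_1=\mathbb P(|Z|>\sqrt{2\ln2})=0.239\ldots$, the threshold of $\ell_1$ decoding.
* (b) $0.311<\beta_2\le\mathbb P(|Z|>1)<0.318$.
* (c) $\beta_{10}>1/2$.
* (d) $1-\beta_k\asymp k^{-1/2}$.

Together these give the following picture, with lower bounds in the low-degree sense.

| Corruption | Equations needed for efficient decoding |
|---|---|
| $\beta<\beta_2\approx0.31$ | $\Theta(n)$ |
| $\beta_{k-1}<\beta<\beta_k$, $k\ge3$ | $n^{k/2+o(1)}$ |
| any $\beta<1/2$ | at most $O(n^5\log n)$ |
| $\beta=1-\alpha$ (list decoding) | $n^{\Theta(1/\alpha^2)}$ |

We now return to QRK. Take the rows uniform on the sphere of radius $\sqrt n$, which is the model of [1] up to scaling. At the iterate $x$, let $r_i=b_i-\langle a_i,x\rangle$ and let $Q(x)$ be the $\lceil qm\rceil$-th smallest $|r_i|$. The method picks $i$ uniformly from $B(x)=\{i:|r_i|\le Q(x)\}$ and moves to
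$$x^+=x+\omega r_ia_i/n .$$
Here $0<q<1$ and $0<\omega\le1$. The method of [1] has $\omega=1$.

**Theorem 4 (Steinerberger's questions).** Fix $\beta\in(0,1)$, $q$ and $\omega$, and let $n,m/n\to\infty$. For some $c>0$, the following hold with probability tending to one over the system.

(a) If $\beta>\beta_1$ and $|x^*|=1$, there is a corruption of at most $\beta m$ entries for which QRK, started at $0$, satisfies $|x_t-x^*|\ge1/2$ for all $t\le e^{c\sqrt n}$ with probability at least $1-e^{-c\sqrt n}$.

(b) Let a fixed set of $\lfloor\beta m\rfloor$ equations receive independent $N(0,\varsigma^2)$ errors, independent of $A$, where $\varsigma>0$ is arbitrary. Put
$$\beta_G(\omega)=\frac{2-\omega}{2-\omega+\sqrt{2/27}\,\omega^{3/2}},\qquad \rho=\varsigma\sqrt{\frac{\omega}{6-\omega}}.$$

* If $\beta<\beta_G(\omega)$ and $q$ is small enough in terms of $\beta$ and $\omega$, then $\mathbb E|x_t-x^*|^2\le(1-c/n)^t|x_0-x^*|^2$ for all $x_0$ and $t$.
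* If $\beta>\beta_G(\omega)$, then for any $q$ and any $x_0$ with $|x_0-x^*|\ge\rho$, we have $|x_t-x^*|\ge\rho/2$ for all $t\le e^{c\sqrt n}$ with probability at least $1-e^{-c\sqrt n}$.

Thus the threshold for global convergence in Question 2 is $\beta_G(1)=0.786\ldots$. QRK passes $50\%$, but it reaches $(100-\varepsilon)\%$ only with damping.

**Limitations.** Reading Theorem 2 as hardness for all polynomial-time algorithms relies on the low-degree heuristic [12]. The constant in Theorem 1 comes from compactness and is not claimed to be practical. Theorem 4(a) establishes the barrier in Question 1, but not its exact location.

**Sources of ideas.** Blindness says that the generative exponent of Damian, Pillaud-Vivien, Lee and Bruna [13] exceeds $k$, and §4 follows their calculation. Label-weighted moments are used in [13, 14, 15], descent along guessed directions in [16], and the sum-of-squares tensor norm in [17]. The main new ingredient is Lemma 5. It handles weights chosen *after seeing $A$*, with no loss in the exponent $k/2$.

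We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. Standard tools (VC bounds, symmetrization, contraction, decoupling, Chevet's inequality) can be found in [18].

## 2. Moment tensors with adversarial weights

**Lemma 5.** Fix $j\ge1$ and $\delta,\eta\in(0,1)$. Suppose $m\ge Cn$ if $j\le2$, and $m\ge Cn^{j/2}\log n$ if $j\ge3$, where $C=C(j,\delta,\eta)$. With probability at least $1-\eta$, the following holds for every $w\in[-1,1]^m$. From $(A,w)$ one can compute in polynomial time a list of at most $300/\delta^2$ unit vectors such that every unit $u$ with
$$\Big|\frac1m\sum_iw_ih_j(\langle a_i,u\rangle)\Big|\ge\delta\tag{1}$$
satisfies $|\langle u,v\rangle|\ge\delta^2/144$ for some $v$ in the list.

*Proof.* Let $H_j(a)$ be the symmetric Hermite tensor, defined by $\langle H_j(a),u^{\otimes j}\rangle=h_j(\langle a,u\rangle)$ for unit $u$. For Gaussian $a$ it satisfies $\mathbb E\langle H_j(a),F\rangle^2\le\|F\|_F^2$, with equality for symmetric $F$. Put
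$$T_w=\frac1m\sum_iw_iH_j(a_i).$$

A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on polynomials in $u\in\mathbb R^n$ of degree at most $2j$ such that $\tilde{\mathbb E}1=1$, $\tilde{\mathbb E}p^2\ge0$ and $\tilde{\mathbb E}[(|u|^2-1)p]=0$ whenever the degrees permit. Define the seminorm
$$\|T\|_\star=\max_{\tilde{\mathbb E}}|\tilde{\mathbb E}\langle T,u^{\otimes j}\rangle|.$$
It is computable by semidefinite programming and dominates $|\langle T,u^{\otimes j}\rangle|$ for every unit $u$. For $U=u^{\otimes p}$ with $p\le j$, the matrix $\tilde{\mathbb E}UU^\top$ is positive semidefinite with trace one. Hence
$$|\tilde{\mathbb E}\,U^\top MU|\le\|M\|.\tag{2}$$

**Step 1: random signs.** We show that, for independent random signs $\epsilon_i$, taking $C$ large makes $\mathbb E\|T_\epsilon\|_\star$ as small as we wish.

Let $g^1,\dots,g^j$ be independent standard Gaussian vectors and $a=j^{-1/2}\sum_lg^l$. Then
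$$\mathbb E[g^1\otimes\dots\otimes g^j\mid a]=j^{-j/2}\sqrt{j!}\,H_j(a).$$
Indeed, both sides are symmetric, so testing against $u^{\otimes j}$ reduces the claim to $n=1$. There both sides have expectation $(t/\sqrt j)^j$ against $e^{ta-t^2/2}$, for all $t$. By Jensen's inequality, absorbing the signs into the first factor,
$$\mathbb E\|T_\epsilon\|_\star\le\frac{j^{j/2}}m\,\mathbb E\|G\|_\star,\qquad G=\sum_{i=1}^mg_i^1\otimes\dots\otimes g_i^j .$$
For $j\le2$, the standard bound $\mathbb E\|G\|\lesssim\sqrt{mn}+n$ suffices.

For $j\ge3$ we use two inequalities from [19], for matrices of dimension $n^{O(1)}$. For fixed $M_i$ and independent signs or standard Gaussians $\epsilon_i$,
$$\mathbb E\Big\|\sum\epsilon_iM_i\Big\|^2\lesssim\log n\cdot\max\Big(\Big\|\sum M_iM_i^\top\Big\|,\Big\|\sum M_i^\top M_i\Big\|\Big).\tag{3}$$
For independent positive semidefinite $X_i$,
$$\mathbb E\Big\|\sum X_i\Big\|\lesssim\Big\|\sum\mathbb EX_i\Big\|+\log n\cdot\mathbb E\max_i\|X_i\|.\tag{4}$$

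Let $p=\lfloor j/2\rfloor$ and $\bar n=n+\log m$. Put $\xi_i=g_i^1\otimes\dots\otimes g_i^p$, $\zeta_i=g_i^{p+1}\otimes\dots\otimes g_i^{2p}$ and $B_i=\xi_i\zeta_i^\top$. Let $\upsilon=\max(\|\sum B_iB_i^\top\|,\|\sum B_i^\top B_i\|)$. By (4),
$$\mathbb E\upsilon\lesssim mn^p+\bar n^{2p}\log n.$$
If $j$ is even, (2), symmetry and (3) give $\mathbb E\|G\|_\star^2\le\mathbb E\|\sum B_i\|^2\lesssim\log n\cdot\mathbb E\upsilon$.

If $j$ is odd, write $g_i=g_i^j$, $G_s=\sum_ig_{is}B_i$ and $U=u^{\otimes p}$. Then $\langle G,u^{\otimes j}\rangle=\sum_{s=1}^nu_s\,U^\top G_sU$. Cauchy–Schwarz for $\tilde{\mathbb E}$, followed by (2) for $U\otimes U$, gives
$$\|G\|_\star^2\le\max_{\tilde{\mathbb E}}\tilde{\mathbb E}\sum_s(U^\top G_sU)^2\le\|M_1\|+\|M_2\|,$$
where
$$M_1=\sum_i|g_i|^2(\xi_i\otimes\zeta_i)(\xi_i\otimes\zeta_i)^\top,\qquad M_2=\sum_{i\ne l}\langle g_i,g_l\rangle B_i\otimes B_l.$$
By (4), $\mathbb E\|M_1\|\lesssim mn+\bar n^j\log n$.

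For $M_2$, condition on the $B_i$. Decoupling gives $\mathbb E\|M_2\|\le4\mathbb E\|\sum_sG_s\otimes G_s'\|$, where $G'_s$ is formed with independent copies $g_i'$ of the $g_i$. Given the $g_i'$, this is a Gaussian series with coefficients $B_i\otimes G_s'$, for which the maximum in (3) is at most $\upsilon\sum_s\|G_s'\|^2$. A second use of (3) gives $\mathbb E\|G_s'\|^2\lesssim\upsilon\log n$. Hence $\mathbb E\|M_2\|\lesssim\sqrt n\log n\cdot\mathbb E\upsilon$.

For both parities,
$$\mathbb E\|G\|_\star^2\lesssim mn^{j/2}\log n+\bar n^j\log^2n .$$
This is an arbitrarily small multiple of $m^2$ when $C$ is large.

**Step 2: all weights at once.** Let $\Lambda=16/\delta$ and
$$N(T)=\min_S\big(\|S\|_F+\Lambda\|T-S\|_\star\big).$$
Let $\mathcal F$ be the set of tensors $F$ with $\|F\|_F\le1$ and $|\langle F,T\rangle|\le\Lambda\|T\|_\star$ for all $T$. The seminorm $N$ is dominated by both $\|\cdot\|_F$ and $\Lambda\|\cdot\|_\star$, so Hahn–Banach gives $N(T)\le\sup_{F\in\mathcal F}\langle F,T\rangle$. Therefore
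$$\sup_wN(T_w)\le\sup_{F\in\mathcal F}\frac1m\sum_i|\langle F,H_j(a_i)\rangle|\le1+\Delta,$$
where
$$\Delta=\sup_{F\in\mathcal F}\Big(\frac1m\sum_i|\langle F,H_j(a_i)\rangle|-\mathbb E|\langle F,H_j(a)\rangle|\Big)\ge0 .$$
Symmetrization and the contraction principle give
$$\mathbb E\Delta\le2\,\mathbb E\sup_{F\in\mathcal F}\langle F,T_\epsilon\rangle\le2\Lambda\,\mathbb E\|T_\epsilon\|_\star .$$
By Step 1 this is at most $\eta$ for large $C$. So, with probability at least $1-\eta$,
$$N(T_w)\le2\quad\text{for all }w\in[-1,1]^m.\tag{5}$$

**Step 3: the list.** By convex programming, find $S$ with $\|S\|_F+\Lambda\|T_w-S\|_\star\le3$. View $S$ as an $n\times n^{j-1}$ matrix. Let $V$ be the span of its left singular vectors with singular value at least $\delta/4$. Then $\dim V\le144/\delta^2$. If $u$ satisfies (1), then
$$\delta/2\le|\langle S,u^{\otimes j}\rangle|\le|S^\top u|\le3|P_Vu|+\delta/4 .$$
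Thus $|P_Vu|\ge\delta/12$, and any orthonormal basis of $V$ is a valid list. ∎

**A fast version for $j\le2$.** For $j=1$, (5) gives $|T_w|\le3$, and the direction of $T_w$ suffices.

For $j=2$, the minimizer $S$ in (5) may be taken symmetric, and $\|\cdot\|_\star$ is the operator norm on symmetric matrices. Hence $\|T_w\|\le3$. With $L=\lceil(16/\delta)^2\rceil$, the singular value $s_{L+1}(T_w)$ is at most $2/\sqrt L+\delta/8\le\delta/4$.

If $n\le L$, take $V=\mathbb R^n$. Otherwise let $V$ be the range of $T_w^t\Omega$, where $t$ is odd and $\Omega$ is an $n\times L$ Gaussian matrix. By [20, Theorems 9.1 and 9.2],
$$\|(I-P_V)T_w\|\le(1+\|\Omega_2\|^2\|\Omega_1^{-1}\|^2)^{1/(2t)}s_{L+1}(T_w),$$
where $\Omega_1,\Omega_2$ are standard Gaussian of sizes $L\times L$ and $(n-L)\times L$. For a suitable $t=O(\log(n/\eta'))$, this is at most $\delta/2$ with probability $1-\eta'$. Then (1) implies $|P_Vu|\ge\delta/6$, so an orthonormal basis of $V$ is again a valid list. A matrix–vector product with $T_w$ costs $O(mn)$, so the total cost is $O(mn\log(n/\eta'))$.

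## 3. The decoder: proof of Theorem 1

Put $\alpha=1-\beta$. We first show that below $\beta_k$, finitely many tests always detect a nonzero moment.

**Lemma 6.** There are $\delta>0$ and a finite set $\mathcal T$ of piecewise linear functions $\mathbb R\to[-1,1]$ with the following property. Suppose a pair $(Y,X)$ satisfies

1. $|\mathbb P(X\in I)-\gamma(I)|\le\delta$ for all intervals $I$;
2. $\mathbb E|X|^k\le\int|z|^kd\gamma+\delta$;
3. $\mathbb P\big(|Y-X|\le\delta(1+|X|)\big)\ge\alpha$.

Then $|\mathbb Ef(Y)h_j(X)|\ge\delta$ for some $f\in\mathcal T$ and $1\le j\le k$.

*Proof.* Let $f_1,f_2,\dots$ be piecewise linear and dense in the unit ball of $C([-\infty,\infty])$. If the lemma fails, then for every $N$ there is a counterexample $(Y_N,X_N)$ with $\delta=1/N$ and $\mathcal T=\{f_1,\dots,f_N\}$. A subsequence converges in law on $[-\infty,\infty]\times\mathbb R$ to a pair $(Y,Z)$ with $Z\sim\gamma$.

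Condition 2 makes $|X_N|^k$ uniformly integrable. Hence $\mathbb Ef_l(Y)h_j(Z)=0$ for all $l$ and $1\le j\le k$, that is, $\mathbb E[h_j(Z)\mid Y]=0$. Each closed set $\{|y-z|\le\varepsilon(1+|z|)\}$ has limiting mass at least $\alpha$, so $\mathbb P(Y=Z)\ge\alpha$. Replacing infinite values of $Y$ by $0$ gives a $k$-blind pair with $\mathbb P(Y\ne Z)\le\beta<\beta_k$, a contradiction. ∎

The lemma remains true when $\delta$ decreases. Assume $\delta\le\alpha^2/50$, and also $\delta\le(\alpha-\frac12)/4$ if $\beta<1/2$.

**The good event.** For large $C$, with probability at least $1-\eta$:

* the conclusion of Lemma 5 holds for all $j\le k$;
* for every unit $u$, the variable $X=\langle a_i,u\rangle$, with $i$ uniform in $\{1,\dots,m\}$, satisfies conditions 1 and 2.

Condition 1 is the VC bound for slabs. Condition 2 follows from Chevet's inequality and Gaussian concentration, which give
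$$\sup_{|u|=1}\|Au\|_k\le\Big(m\int|z|^kd\gamma\Big)^{1/k}+\sqrt n+t$$
with probability at least $1-e^{-t^2/2}$. We work on this event. "Solution" now means a $(\beta,\sigma)$-solution of norm at most $R$.

**One step.** Let $c=\delta^2/144$. Given $x$ and $s>0$, apply Lemma 5 for every $j\le k$ and $f\in\mathcal T$, with weights
$$w_i=f\big((b_i-\langle a_i,x\rangle)/s\big).$$
The *neighbours of $x$ at scale $s$* are the points $x\pm csv$, where $v$ ranges over the resulting lists. Their number is bounded by a constant.

Suppose $x^*$ is a solution, $d=|x^*-x|\in[s,(1+\delta)s]$, and $\sigma\le\delta s$. Put $u=(x^*-x)/d$. The pair
$$Y=(b_i-\langle a_i,x\rangle)/s,\qquad X=\langle a_i,u\rangle$$
satisfies condition 3, because $|Y-(d/s)X|\le\delta$ on at least $\alpha m$ indices. By Lemmas 6 and 5, some listed $v$ has $|\langle u,v\rangle|\ge c$. So some neighbour $x'$ satisfies
$$|x'-x^*|^2\le d^2-2c^2sd+c^2s^2\le(1-c^2/4)d^2.\tag{6}$$

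**Pruning.** Choose $M>1$ with $\gamma(|z|>M-1)\le\alpha/4$, and put $K=100M/\alpha^2$. Let
$$I_r(x)=\{i:|b_i-\langle a_i,x\rangle|\le Mr\},$$
and call $x$ *$r$-plausible* if $|I_r(x)|\ge\alpha m/2$. By condition 1, if $r\ge\sigma$, every point within $r$ of a solution is $r$-plausible.

If $|x-x'|>Kr$, condition 1 in the direction $x-x'$ gives
$$|I_r(x)\cap I_r(x')|\le(2M/K+\delta)m\le\alpha^2m/25.$$
Suppose there were $N=\lceil4/\alpha\rceil\le5/\alpha$ plausible points at mutual distances exceeding $Kr$. Their sets $I_r$ would cover at least $(N\alpha/2-N^2\alpha^2/50)m\ge3m/2$ indices, which is impossible. So any such family has at most $4/\alpha$ points.

**The algorithm.** We maintain a list $\mathcal L_r$ of at most $4/\alpha$ points such that every solution is within $(K+1)r$ of $\mathcal L_r$. Start with $\mathcal L_R=\{0\}$. Fix an integer $J$ with $2(K+1)(1-c^2/4)^{J/2}\le1$. As long as $r\ge\sigma/\delta$, obtain $\mathcal L_r$ from $\mathcal L_{2r}$ as follows.

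1. Generate all points reachable from $\mathcal L_{2r}$ in at most $J$ neighbour steps. Each step may use any scale $r(1+\delta)^l\le2(K+1)r$, $l=0,1,\dots$.
2. Discard the points that are not $r$-plausible.
3. Keep a maximal subset with mutual distances exceeding $Kr$.

By (6), every solution is within $r$ of a point generated in step 1. That point survives step 2 and is within $Kr$ of a point kept in step 3. So the invariant is preserved. At termination $r<2\sigma/\delta$, which gives the error bound.

There are $O(\ell)$ rounds, each with $O(1)$ calls to Lemma 5. This gives the running times, using the fast version with $\eta'\asymp\eta/\ell$ when $k=2$.

**Unique decoding.** Suppose $\varepsilon=\alpha-\frac12>0$. Let $\operatorname{med}(x)$ be the $\lceil m/2\rceil$-th smallest absolute residual at $x$, and choose $M'$ with $\gamma(|z|>M')\le\varepsilon/4$. For every solution $x^*$ and every $x$,
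$$\tfrac\varepsilon2|x-x^*|-\sigma\le\operatorname{med}(x)\le M'|x-x^*|+\sigma.\tag{7}$$
The upper bound follows directly from condition 1. For the lower bound, at least $\varepsilon m$ indices have $|\langle a_i,x-x^*\rangle|\le\operatorname{med}(x)+\sigma$. If $x\neq x^*$, fewer than $\varepsilon m$ indices have $|\langle a_i,x-x^*\rangle|\le\frac\varepsilon2|x-x^*|$.

Return the list element with the smallest median residual. By (7), it is within $O(\sigma)$ of $x^*$. ∎

Inequality (7) uses only condition 1. So with unlimited computation, $m=O(n)$ suffices for every $\beta<1/2$.

## 4. The lower bound: proof of Theorem 2

Let $\psi_j(y)=\mathbb E[h_j(Z)\mid Y=y]$. Then $\mathbb E\psi_j(Y)^2\le1$, and $\psi_j=0$ for $1\le j\le k$. Under $\mathsf P$, the vector $b$ is independent of $x^*$ and has the same law as under $\mathsf Q$. Given $(b,x^*)$ the rows are independent, and
$$\mathbb E_{\mathsf P}[H_j(a_i)\mid b,x^*]=\psi_j(b_i)\,(x^*)^{\otimes j}.$$

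Expand
$$f=\sum_{d}\Big\langle F_d(b),\bigotimes_iH_{d_i}(a_i)\Big\rangle,$$
where $d\in\mathbb Z_{\ge0}^m$ has $|d|=\sum d_i\le D$ and $F_d$ is symmetric within each block. Orthogonality gives $\operatorname{Var}_{\mathsf Q}f\ge\sum_{d\ne0}\mathbb E\|F_d\|_F^2$. The term $d=0$ has the same mean under both laws. By Cauchy–Schwarz,
$$(\mathbb E_{\mathsf P}f-\mathbb E_{\mathsf Q}f)^2\le\operatorname{Var}_{\mathsf Q}f\sum_{0<|d|\le D}\big\|\mathbb E(x^*)^{\otimes|d|}\big\|_F^2\prod_i\mathbb E\psi_{d_i}(Y)^2 .$$

For independent uniform unit vectors $x,x'$ we have $\|\mathbb Ex^{\otimes t}\|_F^2=\mathbb E\langle x,x'\rangle^t\le(t/n)^{t/2}$. A vector $d$ contributes only if all its nonzero entries exceed $k$. There are at most $2^tm^{t/(k+1)}$ such vectors with $|d|=t$: choose a composition of $t$, and then positions for its at most $t/(k+1)$ parts. So the sum is at most $\sum_{t\ge k+1}\theta^t\le2\theta^{k+1}$. ∎

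**Decoding implies distinguishing.** Let $m/n$ be large and $\alpha=1-\beta$. Accept if the decoder outputs some $\hat x$ with $|\hat x|\ge1/2$ that has at least $\alpha m/2$ residuals of size at most $\alpha/20$. Under $\mathsf P$, with high probability every $\hat x$ within a small constant distance of $x^*$ passes. Under $\mathsf Q$, for fixed $\hat x$ with $|\hat x|\ge1/2$, each residual is that small with probability at most $\alpha/10$. By the VC bound, with high probability no $\hat x$ passes.

## 5. The thresholds: proof of Theorem 3

We use the fact that, among events $E$ of a given probability, $\mathbb E[W(Z);E]$ is maximized by a superlevel set of $W$.

**(a)** Let $t_0=\sqrt{2\ln2}$, so that $\mathbb E[|Z|;|Z|>t_0]=\frac12\mathbb E|Z|$. For a $1$-blind pair,
$$0=\mathbb E[Z\operatorname{sign}Y]\ge\mathbb E|Z|-2\mathbb E[|Z|;Y\ne Z].$$
Hence $\mathbb P(Y\ne Z)\ge\mathbb P(|Z|>t_0)$.

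For $0<t\le t_0$, define the *reflection channel* as follows. Set $Y=Z$ if $|Z|\le t$. Otherwise set $Y=-\operatorname{sign}(Z)\,\Xi$, where $\Xi$ is independent of $Z$ with density proportional to $y\phi(y)$ on $(0,t)$. For bounded odd $g$, direct integration gives
$$\mathbb E[Zg(Y)]=-\frac{2\phi(t)-\phi(0)}{\phi(0)-\phi(t)}\;\mathbb E[Zg(Z);|Z|\le t].\tag{8}$$
For even $g$ the left side vanishes by symmetry. At $t=t_0$ the prefactor is zero, so the pair is $1$-blind.

**(b), lower bound.** Let $s=10/13$ and $\kappa=130/69$, so that $\kappa(1-s^2)=s$. Define
$$p(y,z)=\begin{cases}z\operatorname{sign}y,&|y|>s,\\ \kappa(1-z^2),&|y|\le s.\end{cases}$$
A $2$-blind pair has $\mathbb Ep(Y,Z)=0$. Put
$$U(z)=\max(|z|,\kappa(1-z^2)),\qquad W(z)=U(z)+\max(|z|,\kappa(z^2-1)).$$
Then $p(z,z)=U(z)$, and $p(y,z)\ge U(z)-W(z)$ for all $y$. Hence $\mathbb E[W(Z);Y\ne Z]\ge\mathbb EU(Z)$.

On $|z|\le s$ we have $W\le\kappa+1/(4\kappa)<2.02$. On $s\le|z|\le1/s$ we have $W=2|z|$, and $W$ increases with $|z|$ thereafter. So $\{|z|>1.012\}$ is a superlevel set of $W$. Integration gives
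$$\mathbb E[W(Z);|Z|>1.012]=4\phi(1.012)+\tfrac{200}{69}\phi(1.3)<1.4531,$$
$$\mathbb EU(Z)=\tfrac{338}{69}\phi(10/13)>1.4537 .$$
Therefore $\beta_2\ge\mathbb P(|Z|>1.012)>0.3115$.

**(b), upper bound.** We construct a $2$-blind pair with $Y=Z$ whenever $|Z|<1$. The map $L(z)=z/(z^2-1)$ is injective on each of $\{|z|<1\}$ and $\{|z|>1\}$, and $L(-1/z)=L(z)$. Let $\mu$ and $\nu$ be the images under $L$ of
$$(1-y^2)\phi(y)\mathbf 1_{|y|<1}\,dy\qquad\text{and}\qquad(z^2-1)\phi(z)\mathbf 1_{|z|>1}\,dz.\tag{9}$$
Both are symmetric, have mass $2\phi(1)$, and have finite first moment. Substituting $y=-1/z$ gives, for $|z|>1$,
$$\frac{d\mu}{d\nu}(L(z))=\frac{\phi(1/z)}{z^4\phi(z)}=e^{\sinh\vartheta-2\vartheta},\qquad\vartheta=\log z^2.$$
As $|z|$ increases, this ratio crosses $1$ exactly once, from below, while $|L(z)|$ decreases. So $\nu\le\mu$ on some interval $[-s_0,s_0]$, and $\nu\ge\mu$ outside it.

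Given a convex $f$, subtract the affine function that agrees with it at $\pm s_0$. The difference is nonpositive inside the interval and nonnegative outside. Hence $\int f\,d\mu\le\int f\,d\nu$.

Strassen's theorem [21] says that measures in this convex order admit a martingale coupling. So there is a measure $\pi(dy,dz)$ with marginals (9) under which the conditional mean of $L(z)$ given $y$ is $L(y)$.

Set $Y=Z$ on $\{|Z|<1\}$. On $\{|Z|>1\}$, give $(Y,Z)$ the law $\pi(dy,dz)/(z^2-1)$. Then $Z\sim\gamma$, and for bounded $f$,
$$\mathbb E[f(Y)(Z^2-1)]=\int_{-1}^1f(y)\big[(y^2-1)+(1-y^2)\big]\phi(y)\,dy=0,$$
$$\mathbb E[f(Y)Z]=\int_{-1}^1f(y)\big[y+L(y)(1-y^2)\big]\phi(y)\,dy=0 .$$

**(c)** Let $K_N(y)=\sum_{j=0}^Nh_j(y)^2$. For a $2N$-blind pair,
$$\mathbb P(Z=y\mid Y=y)\,K_N(y)^2\le\mathbb E\Big[\Big(\sum_{j=0}^Nh_j(y)h_j(Z)\Big)^2\,\Big|\,Y=y\Big]=K_N(y).$$
Dividing by $K_N(y)$ and integrating gives
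$$\mathbb E[K_N(Z);Y=Z]\le1.\tag{10}$$
Expanding the Hermite polynomials gives
$$K_5(y)=\tfrac{15}8+y^2+\tfrac{y^2}{120}\Big[\big(y^4-\tfrac{15}2y^2+10\big)^2+\tfrac{55}4y^4+5\Big]\ge\tfrac{15}8+y^2 .$$
Let $p=\mathbb P(Y=Z)$. Since $\phi\le(2\pi)^{-1/2}$, we have $\mathbb E[Z^2;Y=Z]\ge\pi p^3/6$. So a $10$-blind pair has $\frac{15}8p+\frac\pi6p^3\le1$, which forces $p<0.499$.

**(d)** We use the classical Christoffel function estimates [22]: $K_N(y)\phi(y)\le C\sqrt N$ for all $y$, and $K_N(y)\phi(y)\ge c\sqrt N$ for $|y|\le c\sqrt N$. Since also $K_N(y)\ge y^2$, we have $\inf K_N\gtrsim\sqrt N$. Then (10) gives $1-\beta_k\lesssim k^{-1/2}$.

Conversely, let $\deg p\le k$. Cauchy–Schwarz and the first estimate give $\|p\sqrt\phi\|_\infty^2\lesssim\sqrt k\,\|p\sqrt\phi\|_2^2$. Rescaling the variable by $\sqrt2$ yields
$$\|p\phi\|_\infty^2\lesssim\sqrt k\,\|p\phi\|_2^2\le\sqrt k\,\|p\phi\|_\infty\|p\phi\|_1 .$$
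Hence $|p(y)|\le B\int|p|\,d\gamma$ for $|y|\le1$, where $1\le B\lesssim\sqrt k$. By Hahn–Banach there is a function $g_y$ with $|g_y|\le B$ and $\int pg_y\,d\gamma=p(y)$ for all such $p$. Taking the one of least $L^2(\gamma)$ norm makes the choice measurable in $y$.

The probability measure $\lambda_y=B^{-1}\delta_y+(1-g_y/B)\gamma$ has the same first $k$ moments as $\gamma$. The measure $\frac13\mathbf 1_{|y|\le1}\gamma(dy)\lambda_y(dz)$ has $z$-marginal at most $\gamma$. Give the remaining Gaussian mass the label $Y=2$. The resulting pair is $k$-blind and has $\mathbb P(Y=Z)\ge\gamma([-1,1])/(3B)\gtrsim k^{-1/2}$. ∎

## 6. Quantile Kaczmarz: proof of Theorem 4

### Uniform approximation

With probability tending to one, $\sum_i\langle a_i,v\rangle^2\le2m$ for all unit $v$.

Suppose the pairs $(a_i,b_i)$ are i.i.d., and let $r=(b-\langle a,x\rangle)/s$ with $s>0$. For intervals $I,I'$, the sets $\{r\in I,\ \langle a,v\rangle\in I'\}$ form a class of VC dimension $O(n)$. Their empirical probabilities are therefore uniformly within $o(1)$ of their true probabilities. For bounded $t$, the same holds for the averages of
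$$r^2\mathbf 1_{|r|\le t}\qquad\text{and}\qquad r\langle a,v\rangle\mathbf 1_{|r|\le t}.$$
To see this, truncate at $|\langle a,v\rangle|\le M$, which costs $O(t/M)$, and approximate by step functions. In part (b) we apply this separately to the clean and the corrupted rows.

The expectations below involve at most two orthonormal coordinates of $a$. These have unit variance and converge in total variation to independent Gaussians. So we may compute with Gaussians, at a uniform cost of $o(1)$. Whenever the residual has no atoms, $|B(x)|=(q+o(1))m$, and the probability that its absolute value is at most $Q(x)$ is $q+o(1)$.

### A trapping lemma

Write $\Delta V=V(x^+)-V(x)$.

**Lemma 7.** Suppose $V(x_0)\le0$ and, for constants $\theta,c,C>0$:

* if $V(x)\le0$, then $V(x^+)\le C/\sqrt n$;
* if $0<V(x)\le\theta$, then $|\Delta V|\le C/\sqrt n$, $\mathbb E(\Delta V)^2\le C/n^2$ and $\mathbb E\Delta V\le-c/n$.

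For large $n$, the probability that $V$ exceeds $\theta$ within $N$ steps is at most $(1+3N)e^{-\theta\sqrt n/C}$. If the hypotheses hold only before a stopping time, the conclusion holds up to that time.

*Proof.* Let $\lambda=\sqrt n/C$. In the first case $e^{\lambda V(x^+)}\le3$. In the second case $\mathbb Ee^{\lambda\Delta V}\le1-\lambda c/n+\lambda^2C/n^2\le1$. So $e^{\lambda V(x_t)}-3t$ is a supermartingale until $V$ exceeds $\theta$. Apply optional stopping and Markov's inequality. ∎

We will take $V$ to be $\langle x,x^*\rangle$ or, up to sign and an additive constant, a squared distance to a fixed point. Wherever $Q(x)$ and that distance are bounded, the bounds on $|\Delta V|$ and $\mathbb E(\Delta V)^2$ follow from $|a_i|=\sqrt n$ and $\sum_i\langle a_i,v\rangle^2\le2m$.

### Part (a)

Choose $t<t_0$ with $\mathbb P(|Z|>t)<\beta$. Generate $b_i$ from $\langle a_i,x^*\rangle$ by the reflection channel of §5. With high probability at most $\beta m$ entries change. Also $|b_i|\le t<\sqrt2$, so Markov's inequality gives $Q(x)\le t+2|x|/\sqrt{1-q}$.

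*The iterates stay bounded.* Since $\omega\le1$,
$$|x^+|^2-|x|^2\le\frac\omega n\big(b_i^2-\langle a_i,x\rangle^2\big).$$
For $x\ne0$, at most $qm/2$ indices have $|\langle a_i,x\rangle|\le q|x|/2$. So the mean of $\langle a_i,x\rangle^2$ over $B(x)$ is at least $q^2|x|^2/8$. Lemma 7 therefore applies to $V=|x|^2-24/q^2$ with $\theta=1$, and confines the iterates to a fixed ball for the required time.

*The iterates do not advance toward $x^*$.* Inside that ball, write $x=\mu x^*+sv$, where $s\ge0$ and $v\perp x^*$ is a unit vector. The limiting residual is $r=Y-\mu Z-sZ'$, with $Z'$ an independent standard Gaussian. For $0\le\mu\le1/2$ it has a uniformly bounded density, so $Q(x)$ lies in a fixed compact subset of $(0,\infty)$. The expected increment of $\mu$ is
$$\frac{\omega}{qn}\big(F(\mu,s,Q(x))+o(1)\big),\qquad F(\mu,s,Q)=\mathbb E[Zr\mathbf 1_{|r|\le Q}].$$
The function $F$ is continuous by dominated convergence.

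At $\mu=0$ we have $F=\mathbb E[Zg(Y)]$, where $g(y)=\mathbb E[(y-sZ')\mathbf 1_{|y-sZ'|\le Q}]$ is odd. For $s,y>0$,
$$g(y)=\int_0^Q\frac rs\Big[\phi\Big(\frac{r-y}s\Big)-\phi\Big(\frac{r+y}s\Big)\Big]dr>0 .$$
For $s=0$ we have $g(y)=y\mathbf 1_{|y|\le Q}$. Since $t<t_0$, (8) gives $F(0,s,Q)<0$ in both cases. By compactness, there is $\theta\in(0,1/2]$ such that $F\le-c$ whenever $0\le\mu\le\theta$.

Apply Lemma 7 to $V=\langle x,x^*\rangle$, stopped on leaving the ball. For the required time, the iterates satisfy $|x-x^*|\ge1-\langle x,x^*\rangle\ge1/2$.

### Part (b)

By scaling, take $\varsigma=1$. Let $e=x^*-x\ne0$, and put
$$z_i=\frac{\langle a_i,e\rangle}{|e|},\qquad\bar r_i=\frac{r_i}{|e|},\qquad t=\frac{Q(x)}{|e|},\qquad\tau=\frac{|e|}{\sqrt{1+|e|^2}} .$$
The update gives exactly
$$|e^+|^2=|e|^2\Big(1+\frac\omega n(\omega\bar r_i^2-2\bar r_iz_i)\Big).$$
On clean rows $\bar r=z$. On corrupted rows, in the Gaussian limit, $\bar r\sim N(0,\tau^{-2})$ and $\mathbb E[z\mid\bar r]=\tau^2\bar r$. Hence
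$$(1-\beta)\mathbb P(|Z|\le t)+\beta\,\mathbb P(|Z|\le\tau t)=q+o(1).\tag{11}$$
In particular, $t$ is bounded below in terms of $q$.

Let $\Gamma(t)=\mathbb E[Z^2;|Z|\le t]$. The expectation of $(\omega\bar r^2-2\bar rz)\mathbf 1_{|\bar r|\le t}$ is $-(2-\omega)\Gamma(t)$ on clean rows and $(\omega-2\tau^2)\Gamma(\tau t)/\tau^2$ on corrupted rows. Moreover,
$$\Gamma(\tau t)=\tau^3\int_{-t}^tz^2\phi(\tau z)\,dz=\chi\,\tau^3\Gamma(t)\quad\text{for some }\chi\in[1,e^{t^2/2}].$$
Therefore, uniformly over $x$ with $t$ bounded,
$$\frac{\mathbb E|e^+|^2}{|e|^2}=1+\frac{\omega}{qn}\Big(\Gamma(t)\big[\beta\chi\,\tau(\omega-2\tau^2)-(1-\beta)(2-\omega)\big]+o(1)\Big).\tag{12}$$
The maximum of $\tau(\omega-2\tau^2)$ is $\sqrt{2/27}\,\omega^{3/2}$. It is attained at $\tau^2=\omega/6$, that is, at $|e|=\rho$.

Suppose $\beta<\beta_G(\omega)$. By (11), a small $q$ makes $t$ small uniformly in $x$, so $\chi$ is uniformly close to $1$. The square bracket in (12) is then at most a negative constant. Hence $\mathbb E|e^+|^2\le(1-c/n)|e|^2$ for all $e\ne0$. If $e=0$ and $q<1-\beta$, then $Q(x)=0$ and the iterate does not move. Iterating proves the first claim.

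Suppose $\beta>\beta_G(\omega)$. On $\{|e|\ge\rho/2\}$ the parameter $\tau$ is bounded below, so (11) bounds $t$ above. Each step there has length at most $C|e|/\sqrt n$. Since $\chi\ge1$, the bracket in (12) is at least a positive constant on a shell $\rho^2-\theta\le|e|^2\le\rho^2$, for some $\theta\in(0,3\rho^2/4]$. Lemma 7 with $V=\rho^2-|e|^2$ proves the second claim. ∎

## References

1. S. Steinerberger, Quantile-based random Kaczmarz for corrupted linear systems of equations, arXiv:2107.05554.
2. J. Haddock, D. Needell, E. Rebrova, W. Swartworth, Quantile-based iterative methods for corrupted systems of linear equations, *SIAM J. Matrix Anal. Appl.* 43 (2022).
3. M. Colbrook, G. Stepaniants, Numerical linear algebra, explained: twenty problem resolutions, arXiv:2611.40370.
4. E. Battaglia, J.-F. Cai, J. Chen, A. Ma, D. Needell, T. Wu, Quantile randomized Kaczmarz for streaming linear systems with Massart noise, arXiv:2608.27968.
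5. E. Candès, T. Tao, Decoding by linear programming, *IEEE Trans. Inform. Theory* 51 (2005).
6. C. Dwork, F. McSherry, K. Talwar, The price of privacy and the limits of LP decoding, STOC 2007.
7. S. Karmalkar, E. Price, Compressed sensing with adversarial sparse noise via L1 regression, arXiv:1809.08055.
8. M. Wang, W. Xu, A. Tang, The limits of error correction with $\ell_p$ decoding, ISIT 2010.
9. S. Karmalkar, A. Klivans, P. Kothari, arXiv:1905.05679; P. Raghavendra, M. Yau, SODA 2020; M. Ivkov, P. Kothari, arXiv:2206.10942.
10. I. Diakonikolas, D. Kane, A. Pensia, T. Pittas, A. Stewart, Statistical query lower bounds for list-decodable linear regression, arXiv:2106.09689.
11. I. Diakonikolas, C. Gao, D. Kane, A. Pensia, D. Xie, Robust regression with adaptive contamination in response, arXiv:2604.04228.
12. D. Kunisky, A. Wein, A. Bandeira, Notes on computational hardness of hypothesis testing, arXiv:1907.11636.
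13. A. Damian, L. Pillaud-Vivien, J. Lee, J. Bruna, Computational-statistical gaps in Gaussian single-index models, arXiv:2403.05529.
14. M. Mondelli, A. Montanari, Fundamental limits of weak recovery with applications to phase retrieval, COLT 2018.
15. I. Diakonikolas, G. Iakovidis, D. Kane, N. Zarifis, Robust learning of multi-index models via iterative subspace approximation, arXiv:2502.09525.
16. Y. Li, Y. Liang, Learning mixtures of linear regressions with nearly optimal complexity, COLT 2018.
17. S. Hopkins, J. Shi, D. Steurer, Tensor principal component analysis via sum-of-squares proofs, COLT 2015; B. Barak, A. Moitra, Noisy tensor completion via the sum-of-squares hierarchy, COLT 2016.
18. R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.
19. J. Tropp, The expected norm of a sum of independent random matrices: an elementary approach, *High Dimensional Probability VII*, 2016.
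20. N. Halko, P.-G. Martinsson, J. Tropp, Finding structure with randomness, *SIAM Review* 53 (2011).
21. V. Strassen, The existence of probability measures with given marginals, *Ann. Math. Statist.* 36 (1965).
22. A. Levin, D. Lubinsky, Christoffel functions, orthogonal polynomials, and Nevai's conjecture for Freud weights, *Constr. Approx.* 8 (1992).
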